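\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{notation}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\hfk}{\mathit{HFK}}
\newcommand{\sfh}{\mathit{SFH}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\sln}{\mathfrak{sl}_{n}}
\DeclareMathOperator{\spin}{Spin}
\DeclareMathOperator*{\hocolim}{hocolim}

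\begin{document}

\title{A Stable Homotopy Type for Knot and Sutured Floer Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We associate a finite spectrum to each $\spin^c$ structure on a balanced sutured manifold with $H_2=0$, and prove that its stable homotopy type is a topological invariant. Its homology is sutured Floer homology with integer coefficients. In particular, for every knot in a rational homology sphere, knot Floer homology is the homology of an invariant spectrum. The spectrum is an explicit quotient of finite simplicial complexes. Every finite stable homotopy type occurs for some knot in a rational homology sphere.
\end{abstract}

\tableofcontents

\section{Introduction}

Much of the work on knot homology theories is guided by the parallel between Khovanov--Rozansky homology and knot Floer homology. Dowlin sharpened this parallel by defining Floer-theoretic counterparts $\hfk_n$ of $\sln$ homology for links in general 3-manifolds \cite{Dow1}, and he used them to relate Khovanov homology to knot Floer homology \cite{Dow2}. One basic structure has remained on the quantum side. Lipshitz and Sarkar showed that Khovanov homology is the cohomology of a spectrum whose stable homotopy type is a link invariant \cite{LS}. The program of Cohen, Jones and Segal \cite{CJS} asks for such refinements in Floer theory, and here it leads to two questions:

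\begin{ques}
Is $\widehat{\hfk}(K)$ the homology of a naturally defined spectrum whose stable homotopy type is an invariant of the knot $K\subset S^3$?
\end{ques}

\begin{ques}
Does such a refinement extend to knots in other 3-manifolds, and to sutured manifolds?
\end{ques}

Manolescu and Sarkar \cite{MS}, building on \cite{Sar}, construct spectra from a grid diagram of a link in $S^3$. They conjecture that these do not depend on the grid, and we know of no proof. For a closed rational homology sphere, the Seiberg--Witten Floer spectrum \cite{Man} has homology $\widehat{\mathit{HF}}$ by \cite{LM,KLT}, but we know of no version of it which refines knot Floer homology. In this paper we answer both questions by a different construction. We write $X\approx X'$ if the spectra $X$ and $X'$ are equivalent up to a shift of degree.

\begin{thm}\label{main}
Let $(M,\gamma)$ be a connected balanced sutured manifold with $H_2(M;\Z)=0$, and let $\fs\in\spin^c(M,\gamma)$. The finite spectrum $\cX(M,\gamma,\fs)$ of Definition \ref{defgeneral} is an invariant of $(M,\gamma,\fs)$ up to $\approx$, and
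\[ H_*(\cX(M,\gamma,\fs);\Z)\cong \sfh(M,\gamma,\fs;\Z) \]
as relatively graded groups.
\end{thm}

The shift is fixed by the absolute Maslov grading whenever there is one. Taking $M$ to be the exterior of a ball, or of a knot with two meridional sutures, gives the following.

\begin{cor}
Let $K$ be a knot in a rational homology sphere $Y$. There are invariant finite spectra $\cX(Y,\fs)$ and $\cX(Y,K,\ft)$ with homology $\widehat{\mathit{HF}}(Y,\fs;\Z)$ and $\widehat{\hfk}(Y,K,\ft;\Z)$.
\end{cor}

For a null-homologous knot, Dowlin's reduced theory $\widehat{\hfk}_n(K)$ is $\widehat{\mathit{HF}}(Y)$ when $n=1$ and a regrading of $\widehat{\hfk}(K)$ when $n\ge 2$ \cite{Dow1}. So this whole family acquires a spatial refinement.

We do not frame any moduli spaces of holomorphic discs. The construction has two ingredients:

\vspace{1mm}

$\bullet$ For a sutured handlebody, a suitable cube of bypass triangles determines the Floer complex, and it has only one possible lift to spectra. The lift is an explicit quotient of simplicial complexes (Theorem \ref{unique}).

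$\bullet$ A general sutured manifold is reduced to a handlebody by drilling tunnels and twisting the sutures many times around them.

\vspace{1mm}

\noindent
The first point also shows that $\cX$ is canonical: on handlebodies, any refinement of $\sfh$ compatible with cubes of bypasses agrees with it.

\vspace{2mm}
\noindent
\textbf{Properties of $\cX$} (all up to shifts):

\vspace{1mm}

a) For a product sutured manifold, the only nontrivial $\cX(M,\gamma,\fs)$ is the sphere spectrum.

b) Bypass triangles give cofibration sequences.

c) Boundary connected sum along the sutures gives the smash product. In particular, $\cX(Y\#Y',\fs\#\fs')\approx\cX(Y,\fs)\wedge\cX(Y',\fs')$.

d) Reversing the orientation of $M$, keeping $R_\pm$ fixed, gives the Spanier--Whitehead dual.

e) A knot $K\subset Y$ gives a finite filtration of $\cX(Y,\fs)$ whose quotients are the spectra $\cX(Y,K,\ft)$ with $\ft$ lying over $\fs$.

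\vspace{2mm}

The spectrum $\cX(Y,K,\ft)$ is far from being determined by its homology.

\begin{thm}\label{realize}
For every finite spectrum $E$ there is a null-homologous knot $K$ in a rational homology sphere $Y$, and a $\spin^c$ structure $\ft$, such that $\cX(Y,K,\ft)\approx E$.
\end{thm}

Several ideas here have earlier sources. Bypasses and their exact triangle are due to Honda \cite{Hon}; see also \cite{EVZ}. Ghosh and Li used bypass triangles along meridian discs to compute sutured homologies of some handlebodies \cite{GL}. The interlacing sequences in Section \ref{sec3} come from the contact category of a disc \cite{HT} and the Fukaya categories of its symmetric products \cite{DJL}. Twisting sutures around tunnels is the method of Li and Ye in instanton homology \cite{LY}, and the version we need rests on the large surgery argument of \cite{OS}. Sutured instanton homology has recently been compared with $\sfh$ in \cite{BLSY,Iso}; we do not use those results.

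We expect $\cX$ to agree, up to duality, with the spectra of \cite{MS} and \cite{Man} where both are defined, but we do not prove this. In particular we do not settle the conjecture of \cite{MS} for the grid spectra themselves. We also do not treat cobordism maps, the unreduced theories $\hfk_n$, or manifolds with $H_2\neq 0$, such as exteriors of links with several components.

\section{Bypass Networks}

\begin{notation}
From now on a sutured manifold is connected and balanced, with $H_2(M;\Z)=0$. A handlebody has positive genus. Floer homology has coefficients in $\Z$.
\end{notation}

Such a manifold has connected boundary, and its Heegaard diagrams have no periodic domains. So every diagram is admissible, all coherent systems of orientations are equivalent, and each $\sfh(M,\gamma,\fs)$ is relatively $\Z$-graded. We use three facts from \cite[Section 9]{Juh1}. A product sutured manifold has $\sfh=\Z$. Attaching a product 1-handle does not change $\sfh$. An irreducible sutured manifold which is not taut has $\sfh=0$. In particular, $\sfh$ vanishes for a handlebody if $R_+$ or $R_-$ is compressible, as happens when a suture bounds a disc in the boundary.

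\subsection{Sites}
A \emph{site} is a disc in $\partial M$ which meets $\gamma$ in three parallel arcs. We draw $R_+$ as a thickened graph. A site then becomes a triangle, exactly one side of which is an edge of the graph. Changing the side is a bypass move. We label the vertices $p,q_0,q_1$ so that rotating $pq_0$ clockwise about the \emph{pivot} $p$, across the triangle, gives $pq_1$. The three \emph{states} of the site are
\[ 0:\ \text{the edge } pq_0,\qquad 1:\ \text{the edge } pq_1,\qquad *:\ \text{the edge } q_0q_1 .\]
Choosing another pivot permutes the three names cyclically. The side from which we view $\partial M$, and hence the meaning of clockwise, is fixed in Proposition \ref{floercube}.

\begin{defn}
A \emph{network} is a finite set $N$ of disjoint labelled sites. A \emph{state} of $N$ is an element $v\in\{0,1,*\}^N$, and $\gamma_v$ is the corresponding suture.
\end{defn}

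The number $\chi(R_+)-\chi(R_-)$ over a site does not depend on its state. So the boundary vector fields of the $\gamma_v$ are homotopic relative to the complement of the sites. We identify all the sets $\spin^c(M,\gamma_v)$ by matching vector fields which agree outside small balls around the sites.

\subsection{Cubes and Models}
An \emph{$N$-cube} is a finite CW spectrum $X$ in which each cell has a \emph{level} $\ell\in\{0,1\}^N$, such that for every $v\in\{0,1\}^N$ the cells with $\ell\le v$ form a subspectrum. Every diagram of finite spectra indexed by $\{0,1\}^N$ is equivalent to the diagram of these subspectra for some $N$-cube. An \emph{algebraic} $N$-cube is the same thing with a finitely generated based chain complex over $\Z$ in place of $X$. The arguments of Sections \ref{ssnetwork} and \ref{ssrigid} apply to both kinds.

A subset of a poset is \emph{convex} if it contains every element lying between two of its elements. A convex set $E$ of levels determines a subquotient $X\{E\}$. For a state $v$, let $X_v$ be the subquotient given by
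\[ \ell_i=0 \text{ if } v_i=0,\qquad \ell_i=1 \text{ if } v_i=*,\qquad \text{no condition on $\ell_i$ if } v_i=1 .\]
Thus each site gives cofibration sequences $X_0\to X_1\to X_*$.

\begin{defn}
A \emph{model} for $(M,N,\fs)$ is an $N$-cube $X$ with $H_*(X_v)\cong\sfh(M,\gamma_v,\fs)$, as relatively graded groups, for every state $v$.
\end{defn}

Only abstract isomorphisms are required. Fixing the states of some sites turns a model into a model for the remaining sites. Since a finite spectrum with no homology is contractible, we also have the following.

\begin{lem}\label{vanish}
Let $X$ be a model on a handlebody. Suppose that given states of some of the sites produce a contractible suture, whatever the states of the other sites. Then the subquotient given by these states, together with any convex condition on the levels at the other sites, is contractible.
\end{lem}

\begin{proof}
Filter by the levels at the other sites. Each quotient is some $X_v$ with $\sfh(M,\gamma_v)=0$.
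\end{proof}

\begin{prop}\label{floercube}
Every $(M,N,\fs)$ has an algebraic model.
\end{prop}

\begin{proof}
Put all sites in state $0$. Each site contains an arc crossing its three suture arcs, and this arc is the union of an arc $c^+\subset R_+$ and an arc $c^-\subset R_-$. To obtain the other two states, separate the common endpoint of $c^+$ and $c^-$ along the suture, in one of the two possible orders, and do band surgery on the suture along both arcs.

Let $(\Sigma,\alpha,\beta)$ be a Heegaard diagram for this state. The surfaces $R_-$ and $R_+$ are obtained from $\Sigma$ by surgery along $\alpha$ and $\beta$. So the arcs $c^-$ give disjoint arcs $a\subset\Sigma\setminus\alpha$, and the arcs $c^+$ give disjoint arcs $b\subset\Sigma\setminus\beta$. Attach a band to $\partial\Sigma$ at the ends of $a$, and close $a$ up to a new $\alpha$ circle. This adds a cancelling pair of handles to $M$ and performs the band surgery along $c^-$. The same holds for $b$. So closing up both arcs gives a diagram for the state $1$ or $*$, according to the order of their adjacent ends.

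At each site, draw the arcs for the state $*$ and then slide the end of $a$ past the end of $b$. This gives the state $1$ and creates one crossing $y$. For a generator $\bx$, let its level at this site be $0$ if $y\in\bx$, and $1$ otherwise. Three of the four regions at $y$ meet $\partial\Sigma$. Hence a domain from $\bx$ to $\bx'$ which avoids $\partial\Sigma$ has multiplicity $\pm(\ell(\bx)-\ell(\bx'))$ in the fourth. The sign depends only on the oriented local picture, and it is reversed in the mirror picture. We view $\partial M$ from the side which makes it $+$. Then the Floer complex is an algebraic $N$-cube.

A domain between generators of equal level vanishes near $y$. If the level is $1$, it is a domain in the diagram for the state $*$, with the same holomorphic curves. If the level is $0$, a holomorphic curve in the sense of \cite{Lip} consists of the trivial strip at $y$ and a curve for the diagram with $a$ and $b$ erased, which is a diagram for the state $0$. Coherent orientations restrict to coherent orientations. So the subquotient at each state $v$ is a Floer complex for $(M,\gamma_v)$. The vector fields of corresponding generators agree away from the sites, so this respects $\spin^c$ structures.
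\end{proof}

\subsection{Combining Networks}
Two networks on the same sutured manifold may overlap. The next lemma lets us treat them as if they did not.

\begin{lem}\label{combine}
Let $N$ and $N'$ be networks on a handlebody $H$, with states $v$ and $v'$ such that $\gamma_v=\gamma_{v'}$. There is a network $N''$ such that any model for $(H,N'',\fs)$ yields models $X$ for $(H,N,\fs)$ and $X'$ for $(H,N',\fs)$ with $X_v\approx X'_{v'}$.
\end{lem}

\begin{proof}
Represent each site by an arc meeting $\gamma_v$ at its ends and its midpoint, with the arcs of $N$ and $N'$ in general position. Shrink each site to a small disc at the midpoint by dragging two fingers of the suture along its arc. Orient each finger from its base to its tip. The sites are now disjoint, but an $N$-finger may cross an $N'$-finger. Two such fingers have the same sign, so we can draw both as edges of the graph $R_+$, or both as edges of the graph $R_-$.

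At each crossing put a vertex, join it to the two outgoing segments, and make it the pivot of a new site whose other two vertices are the ends of the two incoming segments. Call this site a \emph{switch}. Two of its states attach the pivot to the incoming $N$-segment or to the incoming $N'$-segment, and we say that the switch is then set to $N$ or to $N'$. Let $N''$ consist of $N$, $N'$ and the switches.

Set all switches to $N$ and put $N'$ in the state $v'$. The $N$-fingers are then intact, and the pieces of the $N'$-fingers are trees which can be retracted by an isotopy away from the sites of $N$. So a model for $N''$ restricts to a model $X$ for $N$. In the same way it restricts to a model $X'$ for $N'$.

Now keep the states $v$ and $v'$, and reset the switches from $N$ to $N'$ one at a time, working along each $N'$-finger from its base. At each stage the fingers form a forest rooted at their bases, and resetting a switch moves the subtree above its pivot from one attaching point to another. The intermediate sutures therefore all retract to $\gamma_v$, compatibly with $\spin^c$ structures. In the third state of the switch this subtree is detached, so there is a contractible suture. Thus each step changes the spectrum only by a shift, and $X_v\approx X'_{v'}$.
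\end{proof}

\section{Defining the Invariant for Handlebodies}\label{sec3}

\subsection{Cuts}
Let $(H,\gamma)$ be a sutured handlebody. A \emph{cut} is a co-oriented properly embedded disc $D$ whose boundary meets $\gamma$, transversely. Near $\partial D$ the region $R_+$ consists of $n=m+1$ \emph{strips}, one of which is chosen as the \emph{root}. We draw the strips horizontally, with the co-orientation pointing right, and number them $1,\dots,m$ going up from the root. The root is numbered either $0$ or $n$.

A \emph{cut system} $\cD$ is a set of disjoint cuts which divide $H$ into balls, called \emph{pieces}. A cut is \emph{outgoing} for the piece on its left and \emph{incoming} for the piece on its right.

An \emph{index} $k$ assigns an integer $0\le k_D\le m_D$ to each cut. Let $P_k$ be the set of points $\xi$ with integer coordinates
\[ t_{D,j},\ s_{D,j}\in\{j,\dots,m_D\},\qquad D\in\cD,\quad 1\le j\le k_D . \]
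We order $P_k$ by setting $\xi\le\xi'$ if $t\le t'$ and $s\ge s'$ in every coordinate. We usually drop the subscript $D$.

Suppose that the sequences $(t_j)$ and $(s_j)$ are strictly increasing at every cut. Then $\xi$ determines sutures on the pieces, as follows.

\vspace{1mm}
$\bullet$ On an outgoing cut, join the strips within each of the \emph{blocks}
\[ \{1,\dots,t_1\},\quad\{t_1+1,\dots,t_2\},\quad\dots,\quad\{t_k+1,\dots,n\}.\]

$\bullet$ On an incoming cut, join the strips $s_1,\dots,s_k$ to the root, and let the others end.
\vspace{1mm}

\noindent
Define
\begin{align*}
U_k&=\{\xi\in P_k : t_j\le s_j \text{ for all $j$, at every cut}\},\\
\Omega_k&=\{\xi\in P_k : \text{all sequences increase strictly, and $R_+$ is a disc on every piece}\}.
\end{align*}
The set $U_k$ is closed downwards. Let $\Omega_k^+$ be the upward closure of $\Omega_k$, and write $|\cdot|$ for the order complex of a poset.

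\begin{defn}
The cut system $\cD$ is \emph{good} if each nonempty $\Omega_k$ is convex and $|\Omega_k|$ is contractible. In this case we define the pointed space
\[ Z_k(\cD)=\big|U_k\cap\Omega_k^+\big|\ \big/\ \big|U_k\cap(\Omega_k^+\setminus\Omega_k)\big| . \]
\end{defn}

As usual, dividing by the empty set adds a disjoint basepoint. We will associate a $\spin^c$ structure $\fs(k)$ to each $k$ with $\Omega_k\ne\emptyset$, and prove the following.

\begin{thm}\label{unique}
Let $\cD$ be a good cut system for $(H,\gamma)$. There is a network $N_\cD$, with a \emph{neutral} state $o$ satisfying $\gamma_o=\gamma$, such that every model $X$ for $(H,N_\cD,\fs)$ has
\[ X_o\approx\Sigma^\infty Z_k(\cD)\quad\text{if }\fs=\fs(k), \]
and has $X_o$ contractible if $\fs$ is not of this form. The same holds for algebraic models, with reduced chains in place of $\Sigma^\infty$.
\end{thm}

\subsection{The Network of a Cut}\label{ssnetwork}
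Near a cut, draw the strips as horizontal lines at heights $0,\dots,m$. For $0\le i,j\le m$, mark the points
\[ u^j_i=(j-m-1,\,i),\qquad w^j_i=(m+1-j,\,i). \]
The network has $m$ \emph{layers}, nested from the outside in. Layer $j$ consists of these triangles:
\[
\begin{array}{lllll}
\text{site}&\text{range}&p&q_0&q_1\\ \hline
\rho_j& &u^j_j&u^j_{j-1}&u^{j-1}_j\\
\lambda_{j,i}&j<i\le m&u^{j-1}_i&u^j_i&u^{j-1}_{i-1}\\
\kappa_{j,i}&j\le i<m&w^j_i&w^j_{i+1}&w^{j-1}_i
\end{array}
\]
They meet only at vertices, and in each one the rotation from $q_0$ to $q_1$ is clockwise. Each has one horizontal side, which we delete from the horizontal lines and replace with the edge given by the state. The \emph{neutral} state is $\rho=1$, $\lambda=0$, $\kappa=1$, and it restores the horizontal lines. The network $N_\cD$ is the union of these sites over all cuts.

For $t,s\in\{j,\dots,m\}$, we say that layer $j$ is in \emph{position} $(t,s)$ if
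\[ \lambda_{j,i}=\begin{cases}1&i\le t\\0&i>t\end{cases}\qquad\qquad \kappa_{j,i}=\begin{cases}0&i<s\\1&i\ge s.\end{cases} \]
In this position a vertical path joins $u^{j-1}_j,\dots,u^{j-1}_t$, and the horizontal edges $u^{j-1}_iu^j_i$ with $j<i\le t$ are missing. Likewise a vertical path joins $w^j_j,\dots,w^j_s$, and the edges $w^j_iw^{j-1}_i$ with $j\le i<s$ are missing.

Let $X$ be a model. For a cell of $X$, let $t_j$ be the largest $i$ for which its level at $\lambda_{j,i}$ is $1$, or $j$ if there is none. Let $s_j$ be the smallest $i$ for which its level at $\kappa_{j,i}$ is $1$, or $m$ if there is none. Let $r_j$ be its level at $\rho_j$. Then position $(t,s)$ is the condition $\{t_j\le t,\ s_j\ge s\}$, and the neutral state of the layer is $\{t_j=j\}$.

\begin{lem}\label{layer}
Put the layers after layer $j$ in the neutral state, and impose any convex condition on the earlier layers and on the other cuts. There is a cofibration sequence
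\[ X\{t_j\le s_j,\ r_j=0\}\longrightarrow X\{t_j=j\}\longrightarrow X\{s_j=m,\ r_j=1\}. \]
\end{lem}

\begin{proof}
We have a cofibration sequence
\[ X\{t_j\le s_j,\ r_j=0\}\longrightarrow X\{t_j\le s_j\}\longrightarrow X\{t_j\le s_j,\ r_j=1\}, \]
so it is enough to show that two inclusions are equivalences.

The quotient of $X\{t_j\le s_j\}$ by $X\{t_j=j\}$ is filtered by the subquotients $\{t_j=i,\ s_j\ge i\}$ with $i>j$. Each of these is position $(i,i)$ with $\rho_j=1$, except that $\lambda_{j,i}=*$. In this state the graph contains the planar cycle
\[ u^{j-1}_j,\ u^j_j,\ \dots,\ w^j_j,\ \dots,\ w^j_i,\ \dots,\ u^j_i,\ u^{j-1}_{i-1},\ \dots,\ u^{j-1}_j , \]
which runs along the inner parts of strips $j$ and $i$. So there is a contractible suture, and Lemma \ref{vanish} applies.

The quotient of $X\{t_j\le s_j,\ r_j=1\}$ by $X\{s_j=m,\ r_j=1\}$ is filtered by the subquotients $\{s_j=i,\ t_j\le i,\ r_j=1\}$ with $i<m$. Each of these is position $(i,i)$ with $\rho_j=*$, except that $\kappa_{j,i}=*$. Now the inner parts of strips $j,\dots,i$, together with the path from $w^j_j$ to $w^j_i$, form a tree which is attached to nothing else. Lemma \ref{vanish} applies again.
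\end{proof}

We say that a state has \emph{index} $k$ if the following holds at each cut, where $k$ stands for $k_D$:

\vspace{1mm}
$\bullet$ The sites $\rho_1,\dots,\rho_k$ are in state $0$.

$\bullet$ If $k<m$, then layer $k+1$ is in position $(m,m)$ with $\rho_{k+1}=*$.

$\bullet$ All later layers are neutral.
\vspace{1mm}

\noindent
There is no condition on the $\lambda$ and $\kappa$ sites of the first $k$ layers. A point $\xi\in P_k$ gives a state $v(\xi)$ of index $k$, by putting layer $j$ in position $(t_j,s_j)$ for $j\le k$.

\begin{lem}\label{states}
If $v$ has index $k$, then either $(H,\gamma_v)$ is a product or $\sfh(H,\gamma_v)=0$. The state $v(\xi)$ is a product if and only if $\xi\in\Omega_k$. The $\spin^c$ structure $\fs(k)$ of this product depends only on $k$, and it determines $k$.
\end{lem}

\begin{proof}
At each cut, draw a curve which comes down from the top just to the left of the column $u^{k+1}$ and reaches strip $k$ at $u^{k+1}_k$. (If $k=m$, it comes straight down to the middle of strip $m$.) It crosses no edge on the way. Continue it inside $R_+$ along the staircase $u^k_k,u^k_{k-1},u^{k-1}_{k-1},\dots$ to the root, and close it up around the back of the annulus. This curve meets $R_+$ in one arc, so it bounds a product disc parallel to $D$. These product discs divide $H$ into balls. If each ball has a connected suture, then $(H,\gamma_v)$ is a product. Otherwise $R_+$ or $R_-$ is compressible.

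Now let $v=v(\xi)$. Suppose that $t_1<\dots<t_j$. Then $u^j_i$ is joined horizontally to the outer point $u^0_i$ when $i>t_j$, and has no edge to its left when $j<i\le t_j$. So if $t_{j+1}\le t_j$, the vertical path on the left of layer $j+1$ is an isolated tree. Otherwise this path joins the outer strips $t_j+1,\dots,t_{j+1}$. Layer $k+1$ joins the remaining strips to the root. Thus the left side either contains a contractible suture or gives the blocks of $\xi$.

On the right, the vertical path of layer $j\le k$ is joined to the root through strip $j$ and the staircase. Suppose that $s_1<\dots<s_j$. If $s_{j+1}\le s_j$, then the paths of layers $j$ and $j+1$ are also joined at height $s_{j+1}$, which makes a planar cycle. Otherwise layer $j+1$ joins the outer strip $s_{j+1}$ to the root. Layer $k+1$ only contributes a tree hanging from $w^k_m$. So the right side either contains a contractible suture or joins $s_1,\dots,s_k$ to the root. This proves the second statement.

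Let $D'$ be a copy of $D$ just to the right of its network. We compute the Euler number on $D'$ of the horizontal plane field of the product, relative to a fixed trivialization along $\partial D'$. The disc $D'$ is isotopic, relative to its boundary, to the union of the product disc and an annulus $A\subset\partial H$. So this number is $\pm(\chi(A\cap R_+)-\chi(A\cap R_-))$, up to a constant depending only on the sutures near $\partial D'$. The region $A\cap R_+$ consists of $n-k$ discs, and $A$ contains $n+1$ arcs of the suture, so $\chi(A\cap R_-)=k+1$. Hence the Euler number is
\begin{equation}\label{euler}
\pm 2k_D+\text{constant}.
\end{equation}
The cuts span $H_2(H,\partial H)$ and $H_1(H)$ is torsion-free, so these numbers determine the $\spin^c$ structure. They also determine $k$.
\end{proof}

\subsection{Rigidity}\label{ssrigid}
For a convex subset $\Omega$ of a finite poset $P$, let $\bS_\Omega$ be the diagram which is the constant sphere spectrum on $\Omega$ and zero elsewhere. It is the cofiber of $\bS_{\Omega^+\setminus\Omega}\to\bS_{\Omega^+}$, and both of these subsets are closed upwards. So for any $U\subset P$,
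\begin{equation}\label{hocolim}
\hocolim_U\bS_\Omega\simeq\Sigma^\infty\big(|U\cap\Omega^+|\,/\,|U\cap(\Omega^+\setminus\Omega)|\big).
\end{equation}

\begin{lem}\label{rigid}
Let $\Omega\subset P$ be convex with $|\Omega|$ contractible. Let $F$ be a diagram of finite spectra on $P$ whose total homology is $\Z$ at points of $\Omega$ and zero elsewhere. If every arrow within $\Omega$ is a homology isomorphism, then $F\approx\bS_\Omega$.
\end{lem}

\begin{proof}
The diagram $F$ is contractible outside $\Omega$. The set $\Omega^+$ is closed upwards in $P$, and $\Omega$ is closed downwards in $\Omega^+$ by convexity. So $F$ is equivalent to the extension by zero of $F|_\Omega$. This restriction takes every arrow to an equivalence and $|\Omega|$ is contractible, so it is equivalent to a constant diagram. A finite spectrum with total homology $\Z$ is a sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
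Apply Lemma \ref{layer} to layer 1 of a cut. Apply it to layer 2 in the first of the two resulting terms, and continue inwards. Then do the same at the other cuts. This expresses $X_o$ as an iterated extension of subquotients $\Phi_k$, one for each index. Here $\Phi_k$ is given by the conditions defining index $k$, together with $t_j\le s_j$ for $j\le k_D$ at each cut.

The cells of $\Phi_k$ are filtered by their coordinates $(t_j,s_j)\in U_k$. The subspectrum of cells with coordinates at most $\xi$ is $F(\xi)=X_{v(\xi)}$. Therefore
\[ \Phi_k\simeq\hocolim_{\xi\in U_k}F(\xi). \]
Indeed, both sides take cofibrations to cofibrations, and for a single cell the statement holds because the part of $U_k$ above a given point has a least element.

By Lemma \ref{states}, $F$ is contractible everywhere unless $\fs=\fs(k)$, and this happens for at most one $k$. For that $k$ we have $X_o\simeq\Phi_k$, and $F$ has homology $\Z$ on $\Omega_k$ and zero elsewhere.

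By convexity, an arrow in $\Omega_k$ is a composite of arrows in $\Omega_k$ which change one coordinate by one. The cofiber of such an arrow is $X_v$ for a state $v$ of index $k$, so its homology is $0$ or $\Z$. A map between two spheres whose cofiber has homology $0$ or $\Z$ is an equivalence. Lemma \ref{rigid} and (\ref{hocolim}) now give the result.
\end{proof}

Together with Proposition \ref{floercube}, the algebraic case gives a combinatorial formula for Floer homology.

\begin{cor}\label{formula}
For a good cut system, $\sfh(H,\gamma,\fs(k))\cong\widetilde H_*(Z_k(\cD);\Z)$ as relatively graded groups, and $\sfh(H,\gamma,\fs)=0$ for all other $\fs$.
\end{cor}

\subsection{Elementary Pieces}
We now show that good cut systems exist. Each coordinate of $P_k$ belongs to exactly one piece, so $\Omega_k$ is a product over the pieces. We will check that each factor has the following form.

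\begin{lem}\label{chain}
List some coordinates as $\eta_1,\dots,\eta_l$. Let $\Omega$ be a nonempty set defined by upper and lower bounds on single coordinates and by inequalities $\eta_{i+1}\ge g_i(\eta_i)$. Suppose that each $g_i$ is nondecreasing, and that each such inequality relates an $s$ coordinate and a $t$ coordinate. Then $\Omega$ is convex and $|\Omega|$ is contractible.
\end{lem}

\begin{proof}
Each inequality defines a set which is closed upwards or closed downwards, so $\Omega$ is convex. Let $\omega_i$ be the least value of $\eta_i$ on $\Omega$. Replace $\eta_1$ by $\omega_1$, then $\eta_2$ by $\omega_2$, and so on. Since $\omega_{i+1}\ge g_i(\omega_i)$, each step stays in $\Omega$. Each step is an order-preserving map which is comparable with the identity, so it is a deformation retraction.
\end{proof}

The first five elementary pieces are cylinders with one incoming and one outgoing cut. The incoming cut has $n$ strips and coordinates $s_1,\dots,s_k$, and the outgoing cut has coordinates $t_j$. The middle column says where the incoming strips go, and the last column is the factor of $\Omega_k$. The factor is empty unless the number of $t$ coordinates is as shown.

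\vspace{2mm}
\begin{center}\small
\begin{tabular}{lll}
rotation & $i\mapsto i+1 \bmod n$ & $t_1\le s_1<t_2\le\dots<t_k\le s_k$\\[1mm]
birth & $i\mapsto i+1$; outgoing strip $1$ is new & $s_1<t_1\le s_2<\dots\le s_k<t_k$\\[1mm]
join & $i\mapsto i$ for $i<n$, and $n\mapsto n-1$ & $s_1\le t_1<s_2\le\dots<s_k\le t_k$\\[1mm]
death & $i\mapsto i-1$; incoming strip $1$ ends & $1=s_1<s_2\le t_1+1<\dots<s_k\le t_{k-1}+1$\\[1mm]
fork & $i\mapsto i+1$, and also $1\mapsto 1$ & $1=t_1\le s_1<t_2\le\dots\le s_k<t_{k+1}$
\end{tabular}
\end{center}
\vspace{2mm}

\noindent
These conditions all come from one observation: $R_+$ is a disc exactly when each block receives exactly one of $s_1,\dots,s_k$ and the root. For a death we also need $s_1=1$, since otherwise strip 1 is isolated, and $s_1$ is then not counted. For a fork we need $t_1=1$, since otherwise there is a cycle, and the first two blocks then count as one.

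The next two pieces have three cuts, with a single arc of the suture joining the two cuts $A$ and $B$ on the same side. All other arcs run from $A$ or $B$ to the third cut $C$. One region of $R_+$ and one region of $R_-$ meet all three cuts.

\vspace{1mm}
$\bullet$ In a \emph{merge}, $A$ and $B$ are incoming. Take the three roots in the common region of $R_+$. The other strips of $C$ are those of $A$ followed by those of $B$.

$\bullet$ In a \emph{split}, $A$ and $B$ are outgoing. On each cut, take the root just below the common region of $R_-$. The strips $1,\dots,n_C$ of $C$ are those of $A$ followed by those of $B$, with strip $n_A$ of $A$ and strip $1$ of $B$ identified.
\vspace{1mm}

\noindent
In both cases, concatenate the sequence of $A$ with the sequence of $B$ increased by $m_A$. The factor of $\Omega_k$ is then $s_1\le t_1<s_2\le\dots<s_k\le t_k$.

The last piece is a \emph{site piece}. It is a cylinder with $i\mapsto i+1$ for $2\le i\le n$. It contains a site with $p$ at incoming strip $1$, with $q_0$ at outgoing strip $2$, and with $q_1$ at outgoing strip $1$. In state $0$ it is a birth. The factors for its three states are
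\begin{align*}
\Omega(1)&=\{\,g(s_1)\le t_1\le s_2<t_2\le\dots\le s_k<t_k\,\},\\
\Omega(0)&=\Omega(1)\cap\{t_1\ge2\},\qquad \Omega(*)=\Omega(1)\cap\{t_1=1\},
\end{align*}
where $g(1)=1$ and $g(s)=s+1$ for $s\ge2$. When $k=0$, the first two are a point and the third is empty. Thus $\Omega(0)$ is closed upwards in $\Omega(1)$, and there is a cofibration sequence
\begin{equation}\label{sitepiece}
\bS_{\Omega(0)}\longrightarrow\bS_{\Omega(1)}\longrightarrow\bS_{\Omega(*)}.
\end{equation}

In every case the inequalities force the sequences to increase strictly, and Lemma \ref{chain} applies. So a cut system with elementary pieces is good.

\begin{lem}\label{exist}
Let $N$ be a network on a handlebody $H$, possibly empty. There is a cut system, disjoint from the sites, whose pieces are elementary and in which each site lies in its own site piece.
\end{lem}

\begin{proof}
Write $H$ as a neighborhood of a directed graph which is either a circle or is trivalent with no sources or sinks. Then $H$ is swept out by meridian discs, with one singular level for each vertex. The boundary of a singular level is a figure eight.

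Isotope the sites and sutures together. Make the sites small, and put them at distinct regular levels in the position required for a site piece. Drag fingers of the suture along the graph so that it meets every level circle away from the sites. Make it pass through the node of each figure eight, in the direction joining the two legs on the same side. Finally make all its other tangencies with the levels nondegenerate and at distinct levels.

Cut between consecutive sites, singular levels and tangencies. A tangency creates or destroys an arc of $R_+$ or of $R_-$ in the level circle, so for a suitable choice of roots it is a birth, death, fork or join. A singular level is a merge or a split. Where two adjacent pieces require different roots, insert rotations.
\end{proof}

\subsection{Invariance}

\begin{defn}\label{defhandle}
Let $\cD$ be a good cut system for $(H,\gamma)$. Set $\cX(H,\gamma,\fs)=\Sigma^\infty Z_k(\cD)$ if $\fs=\fs(k)$, and let it be contractible otherwise.
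\end{defn}

\begin{thm}\label{handleinv}
The spectrum $\cX(H,\gamma,\fs)$ is independent of $\cD$ up to $\approx$. For every network $N$ on $H$ there is a model $X$ with $X_v\approx\cX(H,\gamma_v,\fs)$ for all states $v$.
\end{thm}

\begin{proof}
We first construct models. Take the cut system $\cD$ of Lemma \ref{exist}, which is good for every state of $N$. Let $\Omega_k(v)$ be the set $\Omega_k$ for the state $v$. By (\ref{euler}), the class $\fs(k)$ is the same for all $v$ with $\Omega_k(v)\neq\emptyset$. If $\fs$ is not of this form, take $X$ contractible. If $\fs=\fs(k)$, let $X$ be the diagram
\[ v\longmapsto\hocolim_{U_k}\bS_{\Omega_k(v)},\qquad v\in\{0,1\}^N, \]
with maps induced by the inclusions in (\ref{sitepiece}). By (\ref{sitepiece}), the same formula gives $X_v$ for every $v\in\{0,1,*\}^N$. So $X_v$ is the spectrum which Definition \ref{defhandle} assigns to $\gamma_v$ and $\cD$. By Corollary \ref{formula}, $X$ is a model.

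Now let $\cD_1$ and $\cD_2$ be good cut systems for $(H,\gamma)$. Apply Lemma \ref{combine} to $N_{\cD_1}$ and $N_{\cD_2}$ in their neutral states. The resulting network has a model, so we get models for $N_{\cD_1}$ and $N_{\cD_2}$ whose neutral spectra agree up to a shift. By Theorem \ref{unique}, these are the spectra defined by $\cD_1$ and $\cD_2$.
\end{proof}

\begin{ex}[A solid torus]
Glue two rotation pieces with $n\ge3$ strips into a solid torus, and take $k=1$ at both cuts. With coordinates $(t,s)$ and $(t',s')$ we have
\[ U_k=\{t\le s,\ t'\le s'\},\qquad \Omega_k=\{t'\le s,\ t\le s'\},\qquad \Omega_k^+=P_k. \]
The set $U_k$ has a least element. The set $U_k\setminus\Omega_k$ has the two components $\{t\le s<t'\le s'\}$ and $\{t'\le s'<t\le s\}$, which are contractible by Lemma \ref{chain}. So $Z_k\simeq S^1$, and the Floer homology in this $\spin^c$ structure is $\Z$.
\end{ex}

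\section{Generalization to Sutured Manifolds}

\subsection{Tunnels}
A \emph{tunnel} in $(M,\gamma)$ is a properly embedded arc with both ends on $\gamma$. Removing a neighborhood of it adds an annulus $A$ to the boundary, whose core is the meridian $\mu$. Each circle of $\partial A$ meets the suture twice. We complete the suture in $A$ in the following ways.

\vspace{1mm}
$\bullet$ The suture $\Gamma_n$, for $n\in\Z$, consists of two spanning arcs. It is obtained from $\Gamma_{n-1}$ by a Dehn twist along $\mu$. The direction of twisting is chosen once for each tunnel, and either choice is allowed.

$\bullet$ The sutures $\Gamma_+$ and $\Gamma_-$ each consist of $\mu$ and one boundary-parallel arc at each end of $A$. They give the exteriors of the two vertical arcs obtained by pushing one end of the tunnel into $R_+$ and the other into $R_-$.
\vspace{1mm}

\noindent
A spanning arc of $A$ which meets $\Gamma_\pm$ three times determines a site. For each $n$ and each sign, we get in this way a site in $A$ whose three states are $\Gamma_\pm$, $\Gamma_n$ and $\Gamma_{n-1}$. We call it the $\pm$ site.

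Let $\tau=(\tau_1,\dots,\tau_r)$ be disjoint tunnels. For $n\in(\Z\cup\{+,-\})^r$, let $M_n$ be their exterior with the suture $\Gamma_{n_i}$ on the $i$th annulus, and write $M_\tau=M_{(+,\dots,+)}$. Since $H_2(M)=0$, the exterior also has $H_2=0$, and the meridians $\mu_i$ are linearly independent in its first homology.

We use the $+$ sites to identify $\spin^c(M_n)$ with $\spin^c(M_\tau)$ whenever no $n_i$ is $-$. Filling in the vertical arcs gives a map $\pi:\spin^c(M_\tau)\to\spin^c(M,\gamma)$, whose fibers are the orbits of the lattice spanned by the $\mu_i$. Choose affine functions $\phi_i:\spin^c(M_\tau)\to\Q$ with $\phi_i(\ft+\mu_l)=\phi_i(\ft)+\delta_{il}$. Let $e_i$ be the $i$th unit vector.

\begin{lem}\label{twist}
The meridians can be oriented so that the following hold for $n_i\geq 2$, with a constant $c$ independent of $n$.
\begin{itemize}
\item[(a)] The $i$th $+$ site relates $(M_n,\ft)$, $(M_{n-e_i},\ft-\mu_i)$, and the class $\ft$ with $n_i$ replaced by $+$. The last of these has zero Floer homology if $|\phi_i(\ft)|>c$. Also $\sfh(M_n,\ft)=0$ if $\phi_i(\ft)<-c$.
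\item[(b)] The $i$th $-$ site relates $(M_n,\ft)$ and $(M_{n-e_i},\ft)$. Its third state has zero Floer homology in this class if $|n_i-\phi_i(\ft)|>c$.
\item[(c)] Let $r=1$ and fix $\fs$. If $\pi(\ft)=\fs$ and both $\phi_1(\ft)$ and $n-\phi_1(\ft)$ are large, then $\sfh(M_n,\ft)\cong\sfh(M,\gamma,\fs)$ as relatively graded groups.
\end{itemize}
\end{lem}

\begin{proof}
Choose a diagram $(\Sigma,\alpha,\beta)$ for $M$ in which the vertical arcs are the flow lines through points $z_i$. Removing discs around the $z_i$ gives a diagram for $M_\tau$, and we write $\ft(\bx)$ for the class of a generator $\bx$ in it. The $i$th $+$ site is given by arcs $a_i\subset\Sigma\setminus\alpha$ and $b_i\subset\Sigma\setminus\beta$ running from $\partial\Sigma$ to the $i$th new boundary circle. As in Proposition \ref{floercube}, closing these arcs up with bands gives a diagram $\cH_n$ for $M_n$. After reindexing, $b_i$ spirals in a collar of the new circle and meets $a_i$ there in points $y_{i,1},\dots,y_{i,n_i}$, numbered from the boundary. The crossing of the $+$ site is $y_{i,1}$.

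Orient $\mu_i$ so that replacing $y_{i,j}$ by $y_{i,j+1}$ adds $\mu_i$ to the class of a generator. Then $\bx\cup\{y_{1,j_1},\dots,y_{r,j_r}\}$ has class $\ft(\bx)+\sum(j_i-1)\mu_i$. Outside the collars the diagram does not depend on $n$. So a generator containing $y_{i,j}$ has $\phi_i$ within a bounded distance of $j$, and a generator containing no point of the $i$th collar has $\phi_i$ within a bounded distance of $n_i$. The two other states of the site consist of the generators containing $y_{i,1}$ and of the remaining generators. This proves (a).

For (b), both sites lie in the annulus. So the identifications of $\spin^c(M_n)$ with $\spin^c(M_{n-e_i})$ which they give differ by a multiple of $\mu_i$, and this multiple depends only on the picture in the annulus. We compute it for a diameter of a ball, with ends on an equatorial suture. There $\sfh(M_n)$ is $\Z$ in each of $n$ consecutive classes, and the third states have rank one. The $+$ site removes the lowest class. A half turn of the ball exchanges the two sites and reverses $\mu$, so the $-$ site removes the highest class. Hence it preserves $\ft$.

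Now apply (a) with the two ends of $\tau_i$ exchanged. This gives affine functions $\phi_i'$ on the sets $\spin^c(M_n)$, with linear part opposite to that of $\phi_i$. They drop by one across the $i$th $-$ site, and the third state vanishes when $|\phi_i'|$ is large. So $\phi_i+\phi_i'-n_i$ is a constant independent of $n$ and $\ft$, which proves (b).

For (c) we follow \cite[Section 4]{OS}. Let $\cH'$ be obtained from $\cH_n$ by replacing the closed-up arc $b$ with a core circle of the collar. This circle meets the $\alpha$ curves once, so $\cH'$ is a stabilized diagram for $M$ with a product 1-handle attached. Its generators correspond to those of $(\Sigma,\alpha,\beta)$. Under our hypothesis, the class $\ft$ of $\cH_n$ consists of exactly one generator $\bx\cup\{y_j\}$ for each generator $\bx$ in the class $\fs$.

Perturb the remaining $\beta$ curves, and count holomorphic triangles avoiding the boundary. This gives a chain map from the complex of $\cH_n$ to that of $\cH'$. For one direction of twisting, there is a small triangle $\psi$ from $\bx\cup\{y_j\}$ to $\bx$, supported in the collar and in the thin strips between the $\beta$ curves and their perturbations. It has a unique holomorphic representative.

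Let $\psi'$ be another triangle with nonnegative multiplicities, from the same generator to $\bx'$. On its band, both sides of $b$ lie in regions meeting the boundary, so the boundary of $\psi'-\psi$ contains no multiple of $b$. After subtracting thin periodic domains, $\psi'-\psi$ is therefore a domain from $\bx$ to $\bx'$ in $\cH'$. It agrees with $\psi'$ outside the collar and the thin strips, so it is nonnegative. It is nonzero, since adding a nonzero thin periodic domain to $\psi$ creates a negative multiplicity. As $\cH'$ has no periodic domains, nonnegative domains define a partial order on its generators. So the chain map is triangular with diagonal entries $\pm1$, and it is an isomorphism from the class $\ft$ to the class $\fs$. The other direction of twisting follows by reversing the orientation of the diagram, which dualizes the complexes.
\end{proof}

We call $(n,\ft)$ \emph{deep} if $n\in\Z^r$ and $c<\phi_i(\ft)<n_i-c$ for all $i$, where $c\ge 1$ is as in the lemma. The moves
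\begin{equation}\label{moves}
(n,\ft)\longmapsto(n+e_i,\ft+\mu_i),\qquad (n,\ft)\longmapsto(n+e_i,\ft)
\end{equation}
preserve deep pairs, and each is a bypass whose third state has zero Floer homology. Any two deep pairs over the same $\fs$ can be taken to a common pair by these moves.

\begin{cor}\label{deep}
If $(n,\ft)$ is deep, then $\sfh(M_n,\ft)\cong\sfh(M,\gamma,\pi(\ft))$.
\end{cor}

\begin{proof}
The moves (\ref{moves}) do not change the group. So we may make the pair as deep as we like at each tunnel in turn, and apply Lemma \ref{twist}(c) one tunnel at a time.
\end{proof}

\subsection{Invariance}
By the existence of Heegaard splittings, any system of tunnels can be enlarged to one whose exterior is a handlebody. We call such a system \emph{full}.

\begin{defn}\label{defgeneral}
Choose a full system $\tau$ and a deep pair $(n,\ft)$ with $\pi(\ft)=\fs$. Define $\cX(M,\gamma,\fs)$ to be the spectrum $\cX(M_n,\ft)$ of Definition \ref{defhandle}.
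\end{defn}

\begin{proof}[Proof of Theorem \ref{main}]
The homology is given by Corollaries \ref{formula} and \ref{deep}. By Theorem \ref{handleinv}, each move (\ref{moves}) gives a cofibration sequence with one contractible term. So for fixed $\tau$ the spectrum does not depend on the deep pair. Call it $\cX^\tau(M,\gamma,\fs)$.

Suppose first that $M$ is itself a handlebody. Choose a good cut system $\cD$ for it, with the sites of $N_\cD$ away from the ends of the tunnels. Then $N_\cD$ is also a network on $M_n$. Its identifications of $\spin^c$ structures commute with $\pi$, because they are supported away from the tunnels. Choose $(n,\ft)$ to be deep for all of its finitely many states.

By Theorem \ref{handleinv} there is a model $X$ for $(M_n,N_\cD,\ft)$ with $X_o\approx\cX(M_n,\ft)$. By Corollary \ref{deep}, $X$ is also a model for $(M,N_\cD,\fs)$. So Theorem \ref{unique} identifies $X_o$ with the spectrum defined by $\cD$. Thus, for a handlebody, every $\cX^\tau$ agrees with Definition \ref{defhandle}.

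Now let $M$ be arbitrary, and let $\tau\subset\sigma$ be full systems. Fix a pair $(n,\ft)$ for $\tau$ which is deep enough for $\sigma$ as well. The remaining tunnels of $\sigma$ form a full system in the handlebody $M_n$. The previous paragraph, applied to $M_n$, gives
\[ \cX^\sigma(M,\gamma,\fs)\approx\cX(M_n,\ft)\approx\cX^\tau(M,\gamma,\fs). \]
Any two full systems can be made disjoint by a small isotopy, and their union is contained in a third. So $\cX^\tau$ is independent of $\tau$, including the choices made at each tunnel.
\end{proof}

\subsection{Properties of $\cX$}
Property (a) holds because a finite spectrum with homology $\Z$ is a sphere. Property (b) is the case of one site in the next lemma.

\begin{lem}\label{allmodels}
Every $(M,N,\fs)$ has a model $X$ with $X_v\approx\cX(M,\gamma_v,\fs)$ for all states $v$.
\end{lem}

\begin{proof}
Choose a full system of tunnels with ends away from the sites, and a pair which is deep for all states. Then apply Theorem \ref{handleinv}.
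\end{proof}

\begin{lem}
Properties (c), (d) and (e) hold.
\end{lem}

\begin{proof}
For (c), drilling tunnels in the two summands reduces us to handlebodies. The union of good cut systems for the summands is a good cut system for the sum, in which two pieces have been joined by a product 1-handle. Its sets $U_k$ and $\Omega_k$ are the products of those of the summands. By (\ref{hocolim}), its spectrum is the smash product.

For (d), let $\overline M$ denote $M$ with the opposite orientation and the same regions $R_\pm$. This reverses the Heegaard surface and dualizes the Floer complex. It also reverses the cyclic order of the states at each site. So the Spanier--Whitehead dual of a model on $M$ is a model on $\overline M$, with the states $0$ and $*$ exchanged. If $M$ is a handlebody, apply this to the network $N_\cD$ of a good cut system for $\overline M$, and use Theorems \ref{handleinv} and \ref{unique}. The general case follows because both directions of twisting are allowed.

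For (e), let $M$ be the exterior of a ball centered on $K$, and let $\tau$ be the rest of $K$. Then $M_\tau$ is the knot exterior with two meridional sutures. For one direction of twisting, Lemmas \ref{twist}(a) and \ref{allmodels} give cofibration sequences
\[ \cX(M_{n-1},\ft-\mu)\longrightarrow\cX(M_n,\ft)\longrightarrow\cX(Y,K,\ft), \]
up to shifts. Fix a large value of $n-\phi_1(\ft)$. The middle term is contractible when $\phi_1(\ft)<-c$, and it is $\cX(Y,\fs)$ when $\phi_1(\ft)>c$.
\end{proof}

\section{Realizing Finite Spectra}

We first give a criterion for recognizing $\cX$ from Floer homology alone. Let $\Delta$ be a finite simplicial complex with vertex set $V$, and count the empty set as a simplex.

\begin{lem}\label{criterion}
Let $\tau=(\tau_u)_{u\in V}$ be tunnels in $M$, all with the same direction of twisting. Fix $\ft_0\in\spin^c(M_\tau)$ and $\epsilon=\pm1$, and put $\ft_\sigma=\ft_0+\epsilon\sum_{u\in\sigma}\mu_u$ for $\sigma\subset V$. Suppose that:
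\begin{itemize}
\item[(i)] for $\ft$ over $\fs=\pi(\ft_0)$, the group $\sfh(M_\tau,\ft)$ is $\Z$ if $\ft=\ft_\sigma$ with $\sigma\in\Delta$, and is zero otherwise;
\item[(ii)] if $u\in\sigma\in\Delta$, then $\sfh(M_{\tau\setminus\tau_u})$ vanishes in the image of $\ft_\sigma$.
\end{itemize}
Then, up to a shift, $\cX(M,\gamma,\fs)$ is either $\Sigma^\infty|\Delta|$ or its dual.
\end{lem}

\begin{proof}
Give some tunnels the suture $\Gamma_+$ and the others a large twisting. By repeated use of Lemma \ref{twist}(a), the Floer homology in a class $\ft$ is an iterated extension of the groups $\sfh(M_\tau,\ft')$. Here $\ft'$ runs over the classes in the fiber of $\ft$ which agree with $\ft$ in the coordinates of the first kind and are at most $\ft$ in the others.

Take $\ft$ to be the coordinatewise maximum of all the $\ft_\sigma$, and take $n$ large. By (i), increasing $\ft$ by the first move in (\ref{moves}) has a vanishing third term. So $\cX(M,\gamma,\fs)\approx\cX(M_n,\ft)$.

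Consider the network of $+$ sites on $M_n$, labelled so that the suture $\Gamma_{n_u}$ is the state $*$. Let $X$ be the model of Lemma \ref{allmodels} in the class $\ft$. Then $\cX(M_n,\ft)$ is the total cofiber of the diagram $v\mapsto X_v$ on $\{0,1\}^V$. The vertices of this cube correspond to the subsets $\sigma\subset V$, in an order-preserving or order-reversing way. By (i) and the first paragraph, the homology at $\sigma$ is $\sfh(M_\tau,\ft_\sigma)$.

Next consider the cofiber of the edge between $\sigma\setminus\{u\}$ and $\sigma$, where $\sigma\in\Delta$. By (i) and Lemma \ref{twist}(a), we may give the other tunnels the suture $\Gamma_+$ and increase the $u$th coordinate of the class without changing its homology. By Lemma \ref{twist}(c), this homology is the group in (ii), so it vanishes.

The poset $\Delta$ is convex and has a least element, so the diagram is $\bS_\Delta$ up to a shift, by Lemma \ref{rigid}. If the correspondence reverses order, the total cofiber is the cofiber of $\Sigma^\infty|\Delta|_+\to\bS$, which is a shift of $\Sigma^\infty|\Delta|$. If it preserves order, the diagram is dual to this one.
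\end{proof}

\begin{ex}[Independence complexes]\label{graphs}
Let $G$ be a connected simple graph with at least one edge, and let $\Delta$ be the complex of its independent sets of vertices. For each vertex $u$, take a polygon $D_u$ with $2\deg(u)$ sides, labelled alternately $\alpha$ and $\beta$. Mark the corners at which an $\alpha$ side is followed by a $\beta$ side. For each edge $e=uu'$, join a marked corner of $D_u$ and a marked corner of $D_{u'}$ as opposite quadrants of a crossing $x_e$, using each marked corner once. The sides at $x_e$ form two arcs $\alpha_e$ and $\beta_e$. Take a regular neighborhood of the union of the polygons, extend the arcs to its boundary, and close each of them up with a band. This is a diagram for a sutured handlebody $M'$, and the $D_u$ are its only regions which miss the boundary.

Let $\fs'$ be the class of the generator $\{x_e\}$. Any generator in this class differs from $\{x_e\}$ by a domain $\sum c_uD_u$. The unmarked corners force $c_u\in\{0,1\}$ (for one direction of the domain), and the crossing $x_e$ forces $c_u+c_{u'}\le1$. So the generators in $\fs'$ correspond to the simplices of $\Delta$.

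Let $\tau_u$ be a tunnel given by the flow line through a point of $D_u$. In the diagram for $M'_\tau$ these generators lie in the distinct classes $\ft_\sigma$, which gives (i). In the diagram for $M'_{\tau\setminus\tau_u}$, the generators $\sigma$ and $\sigma\setminus\{u\}$ form one class. They cancel, because the embedded polygon $D_u$ has a unique holomorphic representative. This gives (ii).
\end{ex}

To pass to knots we use Juh\'asz's decomposition theorem, in the form given in \cite[Proposition 5.4]{Juh2}. Suppose that $M$ has connected boundary and that $M'$ is obtained by decomposing it along a nice surface. (A connected surface whose boundary is one curve crossing the sutures transversely is nice.) Then there is a map $f:\spin^c(M')\to\spin^c(M)$, affine over the inclusion map on $H_1$, such that for every $\fs$ in its image
\begin{equation}\label{decomp}
\sfh(M,\fs)\cong\bigoplus_{f(\fs')=\fs}\sfh(M',\fs').
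\end{equation}
The map $f$ is defined by extending vector fields across the surface, so it commutes with filling in vertical arcs disjoint from the surface.

\begin{proof}[Proof of Theorem \ref{realize}]
Up to a shift, $E$ is $\Sigma^\infty|\Delta|$ for a finite simplicial complex $\Delta$ of positive dimension. After two barycentric subdivisions, $\Delta$ is a flag complex and the complement $G$ of its 1-skeleton is connected. So $\Delta$ is the independence complex of $G$. Let $M'$, $\fs'$ and $\tau$ be as in Example \ref{graphs}.

We modify $M'$ in two ways which do not affect (i) and (ii). First, plumb the bands of $\alpha_e$ and $\beta_e$ to each other many times with the same sign. All four regions at each new crossing meet the boundary, so the generators and domains in $\fs'$ are unchanged. The intersection matrix of the $\alpha$ and $\beta$ curves is now diagonally dominant. So the inclusions $i_\pm:H_1(R_\pm)\to H_1(M')$ are rational isomorphisms. Second, attach product 1-handles until the suture is connected. The manifold $M'$ is still a handlebody.

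Choose a prime $p$ such that $i_\pm$ are isomorphisms modulo $p$, and such that no two distinct $\spin^c$ structures of generators differ by an element of $pH_1(M')$. The map $i_-^{-1}i_+$ preserves the intersection forms, because the kernel of $H_1(\partial M';\Q)\to H_1(M';\Q)$ is Lagrangian. The integral symplectic group surjects onto the symplectic group modulo $p$, with Zariski dense kernel. So there is a diffeomorphism $h:R_+\to R_-$, respecting the sutured orientations, with
\[ i_+\equiv i_-h_*\pmod p\qquad\text{and}\qquad \det(i_+-i_-h_*)\ne0 . \]
Indeed, the second condition is Zariski open, and it holds for the symplectic map $-i_-^{-1}i_+$.

Gluing $R_+$ to $R_-$ by $h$ gives a manifold $M$ with torus boundary and
\[ H_1(M)\cong\Z\oplus\operatorname{coker}(i_+-i_-h_*). \]
The cokernel is finite. So $M$ is the exterior of a null-homologous knot $K$ in a rational homology sphere $Y$, with Seifert surface $R_+$. Give $M$ two meridional sutures. Decomposing along the Seifert surface recovers $M'$, and the kernel of $H_1(M')\to H_1(M)$ lies in $pH_1(M')$.

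The tunnels $\tau_u$ end on the suture of $M'$, so we may regard them as tunnels in $M$ which miss the Seifert surface. We apply (\ref{decomp}) to $M_\tau$ and to each $M_{\tau\setminus\tau_u}$. Suppose that a class supporting Floer homology and a class over $\fs'$ have the same image under $f$. By the choice of $p$ they both lie over $\fs'$, so they differ by a combination of the meridians. The meridians are independent in the exterior of the tunnels in $M$, since $H_2(M)=0$. So the two classes are equal.

Thus $f$ identifies the groups over $\fs'$ with the groups over $\ft=f(\fs')$, and conditions (i) and (ii) hold for $M$. By Lemma \ref{criterion}, $\cX(Y,K,\ft)$ is $E$ or its dual, up to a shift. In the second case, reverse the orientation of $Y$ and use property (d).
\end{proof}

\end{document}
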